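\documentclass[reqno,12pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\FF}{\mathbb F}
\newcommand{\X}{\mathcal X}
\newcommand{\A}{\mathbf A}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\DeclareMathOperator{\N}{N}
\DeclareMathOperator{\Br}{Br}

\title[Affine Ch\^atelet surfaces without Schinzel's hypothesis]{Integral points on affine Ch\^atelet surfaces without Schinzel's hypothesis}
\author{Claude}
\date{Autonomous unpublished manuscript}

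\begin{document}
\begin{abstract}
For affine Ch\^atelet surfaces defined by a product of two quadratic polynomials, we show unconditionally, under a mild condition on the factors, that the integral points are dense in an explicit part of the Brauer--Manin set. We also prove the tuples conjecture for four values of any irreducible binary quadratic form, and cases of it for five values.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $a\ne0,1$ be a squarefree integer, let $K=\QQ(\sqrt a)$, and let $\N_K(x,y)$ be the norm form of $K$ in a basis of its ring of integers. For a separable polynomial $P(t)\in\ZZ[t]$ we study the surface
\begin{equation}\label{eq:X}
X:\quad \N_K(x,y)=P(t)
\end{equation}
and the model $\X$ over $\ZZ$ with the same equation. Write $P=c_0P_1\cdots P_n$, where the $P_i\in\QQ[t]$ are monic and irreducible. The algebras $(a,P_i(t))$ generate a subgroup $\cA$ of $\Br X$. Every integral point lies in the subset $\X(\A_\ZZ)^{\cA}$ of $X(\RR)\times\prod_p\X(\ZZ_p)$ orthogonal to $\cA$.

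Mitankin \cite[Thm~1.1]{Mit} proved a converse, assuming Schinzel's hypothesis and a condition on one of the $P_i$. It says that the $t$-coordinate of a point of $\X(\A_\ZZ)^{\cA}$ can be approximated by that of an integral point, provided that the real point lies on an unbounded component. For rational points and $\deg P\le4$, Schinzel's hypothesis is not needed, by the work of Colliot-Th\'el\`ene, Sansuc and Swinnerton-Dyer \cite{CTSSD}.

Unconditional results on integral points are scarcer. The case $\deg P=2$ belongs to the theory of ternary quadratic forms \cite{CTX}. There are results on average over $P$ by Skorobogatov and Sofos \cite{SS} and by Browning, Sofos and Ter\"av\"ainen \cite{BST}. Iyer \cite{Iye} treats a class of cubics with $a=-1$. Grechuk and Agbanwa \cite{GA} give a procedure that starts from one solution and seeks infinitely many.

The difficulty is already visible for linear factors. Hooley \cite{Hoo} showed in 1973 that any three integers have infinitely many translates consisting of sums of two squares. The \emph{tuples conjecture} predicts this for any $k$ integers for which there is no local obstruction. According to Freiberg's recent account \cite{Fre}, for $k\ge4$ it is known only for special sets.

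We call an adelic point of $X$ \emph{principal} if, for every monic quadratic divisor $R\in\QQ[t]$ of $P$, the algebra $(a,R(t))$ vanishes at each of its components, the real one included. Our main result is unconditional.

\begin{theorem}\label{thm:main}
Let $P(t)\in\ZZ[t]$ be separable of degree $4$, with $\deg P_i\le2$ for all $i$. If $n=2$, assume that $P_1$ and $P_2$ have different splitting fields over $K$. Let $(x_v,y_v,t_v)\in\X(\A_\ZZ)^{\cA}$ be principal. Then for every $q\ge1$ there is a point $(x,y,t)\in\X(\ZZ)$ with
\[
(x,y,t)\equiv(x_p,y_p,t_p)\bmod q\ZZ_p\quad\text{for every prime }p.
\]
In particular, $\X(\ZZ)$ is then Zariski dense.
\end{theorem}

In the next situation the conclusion of \cite[Thm~1.1]{Mit} is recovered in full, and for all three coordinates.

\begin{corollary}\label{cor:full}
Let $P$ be as in Theorem~\ref{thm:main} and monic. Assume that only one prime ramifies in $K$ and that no inert prime divides the resultant of two distinct $P_i$. Then the conclusion of Theorem~\ref{thm:main} holds for every point of $\X(\A_\ZZ)^{\cA}$ whose real component lies on an unbounded component of $X(\RR)$.
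\end{corollary}

The method proves the tuples conjecture for $k=4$, with any irreducible form in place of $x^2+y^2$.

\begin{theorem}\label{thm:four}
Let $f$ be an integral binary quadratic form, irreducible over $\QQ$, and let $h_1,\dots,h_4$ be distinct integers. Assume that for every prime $p$ there is $t_p\in\ZZ_p$ such that $f$ represents each $t_p+h_i$ over $\ZZ_p$. Then there are infinitely many $t\in\ZZ$ such that $f$ represents each $t+h_i$ over $\ZZ$.
\end{theorem}

It also reaches degree five.

\begin{theorem}\label{thm:five}
Let $h_1,\dots,h_5$ be distinct integers and let $P(t)=\prod_{i=1}^5(t+h_i)$.
\begin{enumerate}
\item[(i)] There is an integer $M=M(P)\ge1$ such that the following holds for every squarefree $a\ne1$ with $a\equiv1\bmod8$ and $(a,M)=1$. There are infinitely many $t\in\ZZ$ such that $\N_K$ represents each $t+h_i$ over $\ZZ$. Moreover, the closure of $\X(\ZZ)$ in $\prod_{p\nmid aM}\X(\ZZ_p)$ contains every point for which $P(t_p)$ is a unit at all inert $p$.
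\item[(ii)] If the $h_i$ are congruent modulo $8$, then there are infinitely many $t\in\ZZ$ such that each $t+h_i$ is a sum of two squares.
\end{enumerate}
\end{theorem}

These results fall short of an unconditional form of \cite[Thm~1.1]{Mit} for all quartics. We cannot treat irreducible factors of degree $3$ or $4$, nor points that are not principal. Principal points exist only if the leading coefficient $c_0$ is a norm from $K$.

Let $\cN$ be the group of norms from $K^*$, and $\cN_v$ the group of norms from $(K\otimes\QQ_v)^*$. The following statement takes the place of Schinzel's hypothesis.

\begin{proposition}\label{prop:norms}
Let $P_1,\dots,P_n\in\QQ[t]$ be distinct monic irreducible polynomials of degree at most $2$ whose product has degree $4$. Let $S$ be a finite set of primes. For every prime $p$ let $t_p\in\QQ_p$ be given, with $P_i(t_p)\in\cN_p$ for all $i$ and with $t_p\in\ZZ_p$ if $p\notin S$. Then there is $t\in\QQ$, integral outside $S$ and arbitrarily close to $t_p$ for $p\in S$, such that $P_i(t)\in\cN$ for all $i$.
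\end{proposition}

To prove it we first find a solution with a single unwanted prime $p$ in its denominator. Through this solution passes a two-parameter family of Pell conics. A unit that is a non-residue modulo $p$ moves the solution along its conic to one that is integral at $p$. Genus theory supplies such a unit if a certain R\'edei matrix \cite{Red} is invertible.

The discriminants in the family have the shape $G_1(\xi_1)G_2(\xi_2)$, with binary quartic forms $G_1,G_2$. We have no control over the Legendre symbols between two primes dividing the same factor. However, the symbols between the two factors suffice to make the matrix invertible, and an upper bound sieve shows that the required symbols occur.

Descent on Pell conics in a family was developed by Harpaz \cite{Har}, following Swinnerton-Dyer. Our use of auxiliary primes to reduce the corank of the matrix comes from that method.

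\subsection*{An example}
\begin{example}
Let $m\ge1$ and consider
\[
x^2+y^2=(t^2+m)(t^2+m+1).
\]
If $m\equiv2\bmod4$, one of the two coprime factors is $3$ modulo $4$, so there is no integral point. Otherwise one can choose $t_2\in\ZZ_2$ such that $t_2^2+m$ is either $1$ modulo $8$ or an element of $\cN_2\cap4\ZZ_2$. For odd $p$, the values of $t^2+m$ on $1+p\ZZ_p$ fill a residue class, so both factors can be given even valuation. This yields a principal point, and $\X(\ZZ)$ is Zariski dense by Theorem~\ref{thm:main}.
\end{example}

\subsection*{Structure}
Section~\ref{sec:BM} collects what we need about the Brauer--Manin obstruction. Section~\ref{sec:conics} passes from rational to integral points on a fibre. The Pell conics are constructed in Section~\ref{sec:pell}. Sections~\ref{sec:sieve} and~\ref{sec:units} produce the unit. Section~\ref{sec:proof} proves the results in degree four, and Section~\ref{sec:five} proves Theorem~\ref{thm:five}.

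\subsection*{Notation}
The letters $p,\ell$ denote primes and $v$ a place of $\QQ$. We write $K_v=K\otimes\QQ_v$. Conjugation and norm in a quadratic algebra are denoted by a bar and by $\N$. We use the Hasse norm theorem without comment.

We also use Hecke's equidistribution theorem \cite{Hec} in two forms. Let $F$ be $\QQ$ or a quadratic field.
\begin{itemize}
\item Let $S$ be a finite set of primes and let $\alpha_p\in F_p^*$ for $p\in S$. There is a totally positive $\alpha\in F$, arbitrarily close to each $\alpha_p$, whose divisor away from $S$ is a single prime ideal of degree one and of arbitrarily large norm.
\item Let $M\ge1$ and let $\mathcal D$ be a small disc about $1$ in $K_\infty$. For large $H$ there are $\gg H^2/\log H$ integers $\beta\in H\mathcal D$ with $\beta\equiv1\bmod M$ and $\N\beta$ prime.
\end{itemize}

\section{The Brauer--Manin obstruction}\label{sec:BM}
We refer to \cite[\S1]{CTX} and \cite[\S2]{Mit} for the general theory. The evaluation of $(a,P_i(t))$ on $X(\QQ_v)$ is locally constant. Where $P(t_v)\ne0$ it is given by the Hilbert symbol $(a,P_i(t_v))_v$. So in any approximation problem we may assume that $P(t_v)\ne0$ for all $v$.

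\begin{lemma}\label{lem:kappa}
For a point as in Theorem~\ref{thm:main} with all $P(t_v)\ne0$, there is $\kappa\in\QQ^*$ such that $\kappa^{\deg P_i}P_i(t_v)\in\cN_v$ for all $i$ and $v$. Moreover $c_0\in\cN$.
\end{lemma}
\begin{proof}
The point is principal, so the quadratic $P_i$ satisfy the condition for every $\kappa$. For the same reason, at each $v$ the symbols $(a,P_i(t_v))_v$ of the linear $P_i$ coincide. Their product over $v$ is $1$, by orthogonality to $\cA$. Hence they equal $(a,\kappa)_v$ for some $\kappa$, by \cite[Ch.~III, Thm~4]{Ser}. Since $P(t_v)\in\cN_v$, it follows that $c_0\in\cN_v$ for all $v$.
\end{proof}

\begin{proof}[Deduction of Corollary~\ref{cor:full}]
We show that the point is principal. Let $R$ be a monic quadratic divisor of $P$. The algebra $(a,R(t))$ vanishes on the unbounded real components and at split primes. At an inert prime, one of $R(t_p)$ and $P(t_p)/R(t_p)$ is a unit and their product has even valuation, so the algebra vanishes there too. By orthogonality it vanishes at the one remaining prime.
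\end{proof}

Our starting point for Proposition~\ref{prop:norms} is a result on rational points.

\begin{lemma}\label{lem:CTSSD}
Let $(Q_i)$ consist of one irreducible quartic, or of two coprime irreducible quadratics, in $\QQ[y]$. For every $v$ let $y_v\in\QQ_v$ satisfy $Q_i(y_v)\in\cN_v$ for all $i$. Then there is $y\in\QQ$, arbitrarily close to $y_v$ at any finite set of places, with $Q_i(y)\in\cN$ for all $i$.
\end{lemma}
\begin{proof}
On the projective Ch\^atelet surface $\N z=\prod Q_i(y)$, the rational points are dense in the Brauer--Manin set \cite[Thm~8.11]{CTSSD}. The Brauer group is generated, modulo constants, by $(a,Q_1(y))$. This algebra vanishes at the given points, and it vanishes at every local point for almost all $v$. It therefore vanishes at a sufficiently close rational point.
\end{proof}

\section{Integral points on affine conics}\label{sec:conics}
The next result is a ray class version of \cite[Prop.~1.2]{Mit}, whose use is there credited to Heath-Brown.

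\begin{proposition}\label{prop:conic}
Let $P\in\ZZ[t]$ be separable. Assume that $P$ has a rational root, or two quadratic factors with different splitting fields over $K$. Let $q\ge1$. There is a finite set $\mathcal L$ of primes $\ell\nmid q$, each split in $K$ and such that $P$ has a root modulo $\ell$, with the following property.

Let $m\in\ZZ\cap\cN$ be divisible by every $\ell\in\mathcal L$. For $p\mid q$ let $z_p\in O_K\otimes\ZZ_p$ have norm $m$. Then $m=\N z$ for some $z\in O_K$ with $z\equiv z_p\bmod q$ for all $p\mid q$.

The set $\mathcal L$ can be chosen to avoid any finite set of primes.
\end{proposition}
\begin{proof}
Let $\Gamma$ be the ray class group of $K$ modulo $q$. Consider the prime ideals above large split primes modulo which $P$ has a root. Suppose that a character of $\Gamma$ is trivial on all of them. By Chebotarev's theorem, its class field is contained in the splitting field over $K$ of each linear or quadratic factor of $P$. So the character is trivial, and these ideals generate $\Gamma$. We can therefore choose finitely many of them, say $\mathfrak l_1,\dots,\mathfrak l_k$, above distinct primes, such that each class is represented by the product of a subset. Let $\mathcal L$ be the set of primes below them.

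Write $m=\N z_0$ with $z_0\in K$. For $p\nmid q$ choose $z_p\in O_K\otimes\ZZ_p$ of norm $m$, with $z_p=z_0$ for almost all $p$. At the prime below $\mathfrak l_i$ choose it to be divisible by $\bar{\mathfrak l}_i$. By Hilbert's Theorem~90 there is a finite idele $(w_p)$ with $z_p=z_0w_p/\bar w_p$.

Multiplying $w$ by a uniformiser at $\mathfrak l_i$ keeps every $z_p$ integral. We may therefore assume that $w$ is trivial in $\Gamma$. Then $w=\gamma u$, where $\gamma\in K^*$ and $u$ is a unit idele congruent to $1$ modulo $q$. The element $z=z_0\gamma/\bar\gamma$ equals $z_p\bar u_p/u_p$ for every $p$, so it has the required properties.
\end{proof}

\section{Parabolas and Pell conics}\label{sec:pell}
Let $R(t)=(t+b)^2-\delta\in\QQ[t]$ with $\delta\ne0$. Call a prime $\ell\ge5$ \emph{good} if $b$ is integral at $\ell$ and $a,\delta$ are units at $\ell$. If $z=x+y\sqrt a$ and $c=x-t-b$, then the equation $\N z=R(t)$ becomes
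\begin{equation}\label{eq:par}
ay^2=c^2+2c(t+b)+\delta.
\end{equation}
For fixed $c\ne0$ this is the parabola
\[
t=\phi_c(y)=e(c)+\frac{a}{2c}y^2,\qquad e(c)=-b-\frac{c^2+\delta}{2c}.
\]
If $\delta=\rho^2$, then on this parabola we also have
\begin{equation}\label{eq:split}
-2c\,(t+b\mp\rho)=(c\pm\rho)^2-ay^2.
\end{equation}

\begin{lemma}\label{lem:local}
Let $\ell$ be good and let $t\in\ZZ_\ell$.
\begin{enumerate}
\item[(i)] Suppose that $v_\ell(c)=-1$ and $\leg a\ell=1$, or that $v_\ell(c)=1$ and $\leg{a\delta}\ell=1$. Then \eqref{eq:par} has a solution $y\in\QQ_\ell^*$.
\item[(ii)] If $R(t)\in\cN_\ell$, then \eqref{eq:par} has a solution with $c\in\ZZ_\ell^*$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) is Hensel's lemma. In (ii), suppose first that $R(t)$ is a unit. The conic $x^2-ay^2=R(t)$ has at least $\ell-1$ points over $\FF_\ell$, all smooth, and at most two have $x=t+b$. If $R(t)$ is not a unit, then $t+b$ is a unit. For inert $\ell$ every solution has $\ell\mid x$. For split $\ell$ we can take $x=-t-b$.
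\end{proof}

\begin{lemma}\label{lem:parabola}
Let $S$ be a finite set of primes containing all those that are not good. For $p\in S$ let $t_p\in\QQ_p$ be a point at which each monic irreducible factor of $R$ in $\QQ[t]$ takes a value in $\cN_p$. Let $\Theta$ be a finite set of algebraic numbers that are not roots of $R$. Then there is $c\in\QQ$ with $ac>0$ such that:
\begin{enumerate}
\item[(i)] $t_p\in\phi_c(\QQ_p)$ for $p\in S$;
\item[(ii)] for $p\notin S$, either $c\in\ZZ_p^*$ or $\ZZ_p\subset\phi_c(\QQ_p)$;
\item[(iii)] $\phi_c(y)-\theta$ is irreducible over $K(\theta)$ for all $\theta\in\Theta$;
\item[(iv)] if $R$ is reducible, then $-2c\in\cN$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $p\in S$ take a solution of \eqref{eq:par} at $t_p$ with $c_py_p\ne0$. Then (i) holds for $c$ close to $c_p$.

For $\theta\in\Theta$, the polynomial $c^2+2c(\theta+b)+\delta$ in $c$ has discriminant $4R(\theta)\ne0$. It therefore takes a non-residue value, at some unit $c$, modulo a large prime of degree one of $K(\theta)$. So (iii) follows from a congruence on $c$ at one large prime for each $\theta$.

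By Dirichlet's theorem there is $c$ of the sign of $a$ that meets these conditions and is a unit at all other primes, except that $v_\ell(c)=-1$ at one prime $\ell$. Reciprocity gives
\[
\leg a\ell=\prod_{p\in S}(a,-2c_p)_p.
\]
If $R$ is reducible, every factor is $1$ by \eqref{eq:split}. This gives (iv), and (ii) follows from Lemma~\ref{lem:local}.

If $R$ is irreducible and the product is $-1$, we also prescribe $v_{\ell'}(c)=1$ at a large prime with $\leg a{\ell'}=\leg\delta{\ell'}=-1$. Then $\leg a\ell=1$ in all cases, and Lemma~\ref{lem:local} again gives (ii).
\end{proof}

Now take two coprime polynomials $R_j(t)=(t+b_j)^2-\delta_j$ with $\delta_j\neq0$, for $j=1,2$. From here on, \emph{good} means good for both. Let $Y$ be the variety of triples $w=(t,z_1,z_2)$ with
\[
\N z_1=R_1(t),\qquad \N z_2=R_2(t),\qquad c_1c_2\ne0.
\]
Here $c_j$, $y_j$ and $e_j=e(c_j)$ are defined for $R_j$ as above. We write $Y_t$ for the fibre over $t$. If $R_1(t),R_2(t)\in\cN$, then $Y_t$ satisfies weak approximation, since the conic $\N z=\N z^0$ is parametrised by $z=z^0\xi/\bar\xi$.

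For a point $w$ over a field $k\supset\QQ$, put
\[
D=c_1/c_2,\qquad \eta=y_1+y_2\sqrt D\in k[\sqrt D]=k[T]/(T^2-D).
\]
From $t-e_j=ay_j^2/2c_j$ we get
\begin{equation}\label{eq:pell}
\N\eta=2c_1(e_2-e_1)/a.
\end{equation}
For fixed $c_1,c_2$ this Pell conic is the fibre product of the two parabolas. So if $u\in k[\sqrt D]$ has norm $1$, we obtain a new point $u*w\in Y(k)$ by keeping $c_1,c_2$ and replacing $\eta$ by $u\eta$.

\begin{lemma}\label{lem:move}
\begin{enumerate}
\item[(i)] We have $t((-1)*w)=t(w)$. If $u\in k\sqrt D$ and $u^2=-1$, then $t(u*w)=e_1+e_2-t(w)$.
\item[(ii)] Let $k=\QQ_\ell$ with $\ell$ good, and let $c_1,c_2$ be units. Then $t\in\ZZ_\ell$ if and only if $\eta\in\ZZ_\ell[\sqrt D]$.
\item[(iii)] Let $k=\QQ$. If the monic irreducible factors of $R_1R_2$ take values in $\cN$ at $t(w)$, then they take values in $\cN\cup\{0\}$ at $t(u*w)$.
\end{enumerate}
\end{lemma}
\begin{proof}
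The first claim of (i) is clear. In the second, $y_1^2$ is replaced by $-Dy_2^2$, so $t-e_1$ is replaced by $e_2-t$. Part (ii) follows from \eqref{eq:par}. Part (iii) is clear for quadratic factors, and for linear factors it follows from \eqref{eq:split}, because $c_j$ does not change.
\end{proof}

\section{A sieve result}\label{sec:sieve}
In this section we find almost prime values of a quartic form whose prime factors have almost independent quadratic characters.

\begin{proposition}\label{prop:sieve}
Let $g$ be an anisotropic quadratic form on the $\QQ$-vector space $K$, and put $G(\xi)=g(\xi)\N\xi$. Let $S\supset\{2,3\}$ be a finite set of primes. Assume that for $\ell\notin S$ the form $g$ is $\ell$-integral on $O_K$ and $G$ is separable modulo $\ell$. For $v\in S\cup\{\infty\}$ let $U_v\subset K_v$ be a non-empty open set stable under $\QQ_v^*$.

Then there are constants $r\ge2$ and $C$, and non-empty finite sets $\cZ_1,\cZ_2,\dots$ of integers of $K$ lying in every $U_v$, with the following properties.
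\begin{enumerate}
\item[(i)] For $\xi\in\cZ_\nu$, the part of $|G(\xi)|$ prime to $S$ is a product of $r$ primes with $\nu<\ell_1(\xi)<\dots<\ell_r(\xi)$.
\item[(ii)] The classes of the $\ell_i(\xi)$ modulo $8\prod_{p\in S}p$, and their mutual Legendre symbols, do not depend on $\xi$ or $\nu$.
\item[(iii)] Let $\cQ$ be a finite set of primes outside $S$ with $\sum_{\ell\in\cQ}\ell^{-1/2}\le1$. If $\nu$ is large in terms of $\cQ$, then any given value of the matrix
\[
\left(\leg{\ell_i(\xi)}{\ell}\right)_{i\le r,\ \ell\in\cQ}
\]
is taken by at most $C2^{-r\#\cQ}\#\cZ_\nu$ elements $\xi\in\cZ_\nu$.
\end{enumerate}
\end{proposition}

The point is that $C$ does not depend on $\cQ$.

\begin{proof}
Choose $\xi_0\in O_K$ and a modulus $M$ composed of primes of $S$ such that, for $p\in S$, the class of $\xi_0$ modulo $M$ lies in $U_p$ and the valuations of $\N\xi$ and $g(\xi)$ are finite and constant on it. Choose small closed discs $\mathcal D,\mathcal D'\subset K_\infty$, the second centred at $1$, such that $\mathcal D\mathcal D'\subset U_\infty$ and $G$ has no zero on $\mathcal D\mathcal D'$.

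Let $s$ be a large constant, and let $0<\gamma<1/10$ be a small constant to be chosen after $s$. Until $\gamma$ is chosen, implied constants do not depend on it. Let $H\to\infty$, and put
\[
J=H^\gamma,\qquad T=J^{1/s},\qquad Z=H^2J^2/(\log T)^3.
\]
Call a number \emph{rough} if it is a unit at every prime $\ell\le T$ outside $S$. Let $\cZ$ be the set of products $\xi=\alpha\beta$ of integers of $K$ such that
\[
\alpha\in J\mathcal D,\quad \alpha\equiv\xi_0\bmod M,\qquad \beta\in H\mathcal D',\quad\beta\equiv1\bmod M,
\]
with $\N\beta$ prime and $G(\xi)$ rough. Each $\xi$ arises from $O(1)$ pairs, since it determines the ideal $(\beta)$.

\emph{A lower bound.} There are $\gg H^2/\log H$ choices for $\beta$. For each of them we sieve $\alpha$. For $\ell\le T$ outside $S$, the number $\varrho(\ell)$ of classes $\alpha\bmod\ell$ with $\ell\mid G(\alpha\beta)$ does not depend on $\beta$, and $\varrho(\ell)\le4\ell-3<\ell^2$. As $G$ has two irreducible factors, the product of the $1-\varrho(\ell)/\ell^2$ is $\asymp(\log T)^{-2}$. The remainder for a squarefree modulus $d\le J^{1/2}$ is $O(4^{\omega(d)}J)$. For large $s$, the fundamental lemma \cite[\S6.5]{FI} leaves $\gg J^2/(\log T)^2$ values of $\alpha$. Hence
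\begin{equation}\label{eq:lower}
\#\cZ\gg\gamma Z.
\end{equation}

If $\ell\notin S$ and $\ell^2\mid G(\xi)$, then $\ell^2$ divides $\N\xi$ or $g(\xi)$. So $\xi$ lies in one of at most five lattices of index $\ell^2$. Both forms are anisotropic, so the non-zero vectors of these lattices have length $\gg\ell$. Summing over $\ell>T$ gives $O(H^2J^2/T)$ such $\xi$, and we discard them.

\emph{An upper bound.} Fix $\alpha$ with $\N\alpha$ rough. Fix also a squarefree $m\le H^2J^{-6}$, prime to $\N\alpha$ and composed of primes exceeding $T$. We count the $\beta$ for which $\alpha\beta\in\cZ$, $m\mid g(\alpha\beta)$, and the symbols of $\N\beta$ and $g(\alpha\beta)$ modulo each $\ell\in\cQ$ have prescribed values. We claim that, for $H$ large in terms of $\cQ$, their number is
\begin{equation}\label{eq:upper}
\ll 4^{-\#\cQ}\,\frac{2^{\omega(m)}H^2}{m(\log T)^2},
\end{equation}
with an implied constant independent of $\cQ$.

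Indeed, $\beta$ lies in one of at most $2^{\omega(m)}$ lattices of index $m$ on which $m\mid g(\alpha\beta)$. The non-zero vectors of such a lattice have length $\gg\sqrt m/J$. It therefore has a basis of vectors of length $\ll J\sqrt m\le H/J^2$. So its points in $H\mathcal D'$ are equidistributed modulo any $d\le J$ prime to $m$, with relative error $O(d/J^2)$.

For $\ell\in\cQ$, Weil's bound shows that a proportion $\frac14(1+O(\ell^{-1/2}))$ of the classes modulo $\ell$ have the prescribed symbols. The product of these proportions is $O(4^{-\#\cQ})$. Sieving by the other primes up to $T$ outside $S$ gives \eqref{eq:upper}.

\emph{A large prime factor.} Suppose that no prime factor of $g(\xi)$ exceeds $J^9$. Since $|g(\xi)|\asymp H^2J^2$, it has a divisor $m\le H$ that is a product of exactly $j=\lfloor1/(9\gamma)\rfloor$ primes in $(T,J^9]$. The sum of $2^{\omega(m)}/m$ over such $m$ is at most $\lambda^j/j!$, where $\lambda=2\log(9s)+1$. By the sieve there are $\ll J^2/\log T$ values of $\alpha$.

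Thus \eqref{eq:upper} with $\cQ=\emptyset$ bounds the number of these $\xi$ by $O(Z\lambda^j/j!)$. By \eqref{eq:lower} this is less than $\frac12\#\cZ$ once $\gamma$ is small. We fix such a $\gamma$ and discard these $\xi$ too.

\emph{Conclusion.} The number of primes outside $S$ dividing $G(\xi)$ is now bounded. Passing to a sequence of values of $H$ and to subsets of size $\gg Z$, we obtain (i) and (ii).

For (iii), write the part of $|g(\xi)|$ prime to $S$ as $m\ell^*$, where $\ell^*$ is its largest prime factor. Then $m\ll H^2J^{-7}$, so \eqref{eq:upper} applies. There are $O(1)$ ways to distribute the indices $1,\dots,r$ among $\N\alpha$, $m$, $\N\beta$ and $\ell^*$. Suppose that $\N\alpha$ receives $i$ of them and $m$ receives $i'$, so that $r=i+i'+2$. Each value of $\N\alpha$ comes from $O(1)$ elements $\alpha$.

Once the symbols are prescribed, the prime number theorem in progressions gives
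\[
\#\{\alpha\}\ll2^{-i\#\cQ}\frac{J^2}{\log T},\qquad\sum_m\frac{2^{\omega(m)}}m\ll2^{-i'\#\cQ}
\]
for $H$ large in terms of $\cQ$, with constants independent of $\cQ$. Together with \eqref{eq:upper} this gives $O(2^{-r\#\cQ}Z)$ elements, as required.
\end{proof}

\section{Units that are non-residues}\label{sec:units}
We return to the variety $Y$. Throughout this section we assume that
\begin{equation}\label{eq:generic}
\text{none of }\delta_1,\ a\delta_1,\ a\delta_2\text{ is a square in }\QQ.
\end{equation}

\begin{proposition}\label{prop:unit}
Let $t\in\QQ$ satisfy $R_1(t),R_2(t)\in\cN$. Let $S$ be a finite set of primes outside which all primes are good and $t$ is integral. Let $p\in S$ with $p\equiv1\bmod4$. For $v\in S\cup\{\infty\}$ let $w_v\in Y_t(\QQ_v)$, and assume that $D(w_p)$ and $D(w_\infty)$ are squares. Then there is $w\in Y_t(\QQ)$, arbitrarily close to the $w_v$, such that:
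\begin{enumerate}
\item[(i)] at each $\ell\notin S$, either $c_1$ and $c_2$ are units or $v_\ell(D)$ is odd;
\item[(ii)] $\QQ(\sqrt D)$ is a real quadratic field with a unit of norm $1$ that is not a square modulo the primes above $p$.
\end{enumerate}
\end{proposition}

We use the following piece of classical genus theory.

\begin{lemma}\label{lem:genus}
Let $F=\QQ(\sqrt D)$ be a real quadratic field in which $p\equiv1\bmod4$ splits. Let $\mathcal S\subset\QQ^*/\QQ^{*2}$ be the group of products $d$ of $-1$ and ramified primes such that $\leg dp=1$ and $(d,D)_\ell=1$ for all ramified $\ell$. Then $-D\in\mathcal S$. If $\#\mathcal S=2$, some unit of norm $1$ is not a square modulo the primes above $p$.
\end{lemma}
\begin{proof}
The first claim is clear. Write a unit of norm $1$ as $\varepsilon=\alpha/\bar\alpha=\alpha^2/d$, where $d=\N\alpha$. The map $\varepsilon\mapsto d\in\QQ^*/\QQ^{*2}$ is a homomorphism. Its kernel consists of the squares of the units of norm $1$, so its image has order $4$. Each $d$ in the image is a norm and has even valuation at the unramified primes. If every $\varepsilon$ were a square at $p$, the image would lie in $\mathcal S$.
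\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:unit}]
We may add primes to $S$, provided that the local points chosen there satisfy the open condition (i). Fix $z_j^0\in K$ of norm $R_j(t)$. By Lemma~\ref{lem:local}(ii) we may assume that the $z_j^0$ are units outside $S$.

\emph{Step 1: auxiliary primes.} Let $\Sigma$ be the set of $v\in S$ for which $\QQ_v(\sqrt{D(w_v)})$ is ramified over $\QQ_v$. Let $V\subset\QQ^*/\QQ^{*2}$ be generated by $-1$ and $\Sigma$. Put $\psi_v=(\,\cdot\,,D(w_v))_v$ for $v\in\Sigma$, and $\psi_p=\leg\cdot p$. The values of these characters on the generators of $V$ form a square matrix $M_0$ over $\FF_2$, of size $\#\Sigma+1$. We shall enlarge $S$ until $M_0$ is invertible.

Put $\chi=\leg{a\delta_1}\cdot$. By \eqref{eq:generic} there is a prime $\ell_0\notin S$ with $\leg a{\ell_0}=1$ and $\chi(\ell_0)=-1$. Add it to $S$, with a local point for which $v_{\ell_0}(c_1)=-1$ and $c_2$ is a unit. Lemma~\ref{lem:local} provides such a point, and now $\ell_0\in\Sigma$.

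Suppose that $M_0$ is singular. Then some $d\ne1$ in $V$ is killed by all the $\psi_v$, and some non-empty product $\psi=\prod_{v\in I}\psi_v$ is trivial on $V$. As functions of a prime $\ell\notin S$, both $\leg d\ell$ and $\psi(\ell)$ are non-trivial quadratic Dirichlet characters. The conductor of the second is divisible precisely by the primes of $I$.

Neither character equals $\chi$. If the first did, we would have $\psi_{\ell_0}(d)=\chi(\ell_0)=-1$. If the second did, we would have $\ell_0\notin I$ and $\psi(\ell_0)=-1$, although $\ell_0\in V$. So both are non-trivial on the kernel of $\chi$, and there is a prime $\ell\notin S$ with
\[
\chi(\ell)=1,\qquad\leg d\ell=\psi(\ell)=-1.
\]
Add $\ell$ to $S$, with $v_\ell(c_1)=1$ and $c_2$ a unit, again by Lemma~\ref{lem:local}. This borders $M_0$ by a row outside its row space and a column outside its column space. The size increases by $1$ and the rank by $2$. After finitely many such steps $M_0$ is invertible.

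\emph{Step 2: the sieve.} Put $z_j=z_j^0\xi_j/\bar\xi_j$. Then
\[
c_j=\frac{g_j(\xi_j)}{\N\xi_j},\qquad g_j(\xi)=\tfrac12z_j^0\xi^2-(t+b_j)\xi\bar\xi+\tfrac12\bar z_j^0\bar\xi^2.
\]
In the basis $1,\sqrt a$ the form $g_j$ has discriminant $4a\delta_j$, so it is anisotropic by \eqref{eq:generic}. The form $g_j\N$ is separable modulo each $\ell\notin S$, because $z_j^0$ and $2a\delta_j$ are units there.

Apply Proposition~\ref{prop:sieve} to $g_j$. For $U_v$ take the set of $\xi\in K_v^*$ such that $z_j^0\xi/\bar\xi$ is close to the $z_j$-coordinate of $w_v$. It is non-empty by Hilbert's Theorem~90. We obtain integers $r_j$ and sets $\cZ_\nu^{(j)}$, for $j=1,2$.

Take $\xi_1$ and $\xi_2$ from these two families, with disjoint sets of primes. Number those primes $\ell_1,\dots,\ell_r$, where $r=r_1+r_2$. The resulting point $w$ is close to the $w_v$ and satisfies (i). Modulo squares we have $D=D_0\ell_1\cdots\ell_r$, with a fixed positive $S$-unit $D_0$.

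\emph{Step 3: the R\'edei matrix.} Let $M_1$ be the square matrix over $\FF_2$ obtained by evaluating the characters $\psi_v$, and $(\,\cdot\,,D)_{\ell_i}$ for $i<r$, on the generators of $V$ and on $\ell_1,\dots,\ell_{r-1}$. Any element of $\mathcal S$, multiplied by $-D$ if necessary, does not involve $\ell_r$ and so lies in the kernel of $M_1$. By Lemma~\ref{lem:genus} it is enough to make $M_1$ invertible.

For $j\ne i$ we have
\[
(\ell_j,D)_{\ell_i}=\leg{\ell_j}{\ell_i},\qquad(\ell_i,D)_{\ell_i}=\leg{-D_0}{\ell_i}\prod_{k\ne i}\leg{\ell_k}{\ell_i}.
\]
By Proposition~\ref{prop:sieve}(ii) and quadratic reciprocity, $M_1$ is therefore a fixed function of the $r_1\times r_2$ matrix $\sigma$ of symbols between the primes of $\xi_1$ and those of $\xi_2$. Changing the symbol between $\ell_i$ and $\ell_j$ adds $(\mathbf e_i+\mathbf e_j)(\mathbf e_i+\mathbf e_j)^{\mathsf T}$ to the lower right block. Here $\mathbf e_1,\dots,\mathbf e_{r-1}$ is the standard basis of $\FF_2^{r-1}$ and $\mathbf e_r=0$.

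Choose a spanning tree of the complete bipartite graph on the two sets of primes. The vectors $\mathbf e_i+\mathbf e_j$ attached to its edges form a basis of $\FF_2^{r-1}$. In this basis, changing the symbols along the tree adds an arbitrary diagonal matrix $\operatorname{diag}(x_1,\dots,x_{r-1})$ to the lower right block. The determinant is then multilinear in the $x_i$, and the coefficient of $x_1\cdots x_{r-1}$ is $\det M_0\ne0$. A non-zero multilinear polynomial does not vanish on all of $\FF_2^{r-1}$. Hence there is a sign matrix $\sigma^*$ for which $M_1$ is invertible.

\emph{Step 4: the matrix $\sigma^*$ occurs.} Choose $k$ values of $\xi_1$ whose sets of primes are disjoint, with union $\cQ$ satisfying $\sum_{\ell\in\cQ}\ell^{-1/2}\le1$. Let $\nu$ be large. By Proposition~\ref{prop:sieve}(iii), the proportion of $\xi_2\in\cZ_\nu^{(2)}$ that give $\sigma\ne\sigma^*$ with each of these $k$ values is at most
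\[
C\,(1-2^{-r_1r_2})^k.
\]
As $C$ does not depend on $k$, this is less than $1$ for large $k$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}
\begin{proof}[Proof of Proposition~\ref{prop:norms}]
Write $\prod P_i=R_1R_2$ with monic quadratics $R_j$, and with $R_1$ irreducible if possible. We are free to enlarge $S$, so we assume that all primes outside $S$ are good. Whenever we apply Lemma~\ref{lem:parabola}, we add to $S$ the primes at which $c$ is not a unit. Then $t_p\in\phi_c(\QQ_p)$ for all $p\in S$, and $\phi_c$ has integral coefficients outside $S$.

\emph{Reductions.} If $a\delta_j$ is a square, then $R_j$ is irreducible and all its values on $\QQ$ lie in $\cN$. In this case we apply Lemma~\ref{lem:parabola} to the other factor and take $t=\phi_c(y)$, with $y$ given by strong approximation. So we may assume that neither $a\delta_1$ nor $a\delta_2$ is a square.

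Apply Lemma~\ref{lem:parabola} to $R_1$, with $\Theta$ the set of roots of $R_2$. For $p\notin S$, the set $\phi_c(\ZZ_p)$ meets $(p+1)/2\ge3$ residue classes. It therefore contains a point at which $R_2$ is a unit. So the irreducible polynomials $P_i(\phi_c(y))$, for $P_i\mid R_2$, simultaneously take values in $\cN_p$ at every prime $p$.

Suppose that all the $P_i$ are linear. By \eqref{eq:split}, the two factors of $R_1$ take values in $\cN\cup\{0\}$ on $\phi_c(\QQ)$. The other two become quadratics in $y$ that are irreducible over $K$, with leading coefficient $a/2c=(-a)/(-2c)\in\cN$. So the proposition reduces to the same statement for these two quadratics. We may therefore assume \eqref{eq:generic}.

\emph{Step 1: neighbourhoods.} For $\ell\in S$ let $\Omega_\ell$ be a small neighbourhood of $t_\ell$ containing no root of $R_1R_2$. Our aim is to have $t\in\Omega_\ell$. Choose a point of $Y(\QQ_\ell)$ above $t_\ell$ with $y_1y_2\ne0$. Near this point $D$ varies by the square of a continuous function, so the algebras $\QQ_\ell[\sqrt D]$ can be identified. Their integral elements of norm $1$ form a profinite group.

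By continuity there are open neighbourhoods $W_\ell$ of the chosen points, and an even integer $n_0$, such that
\begin{equation}\label{eq:stay}
t(u^{n_0}*w)\in\Omega_\ell\quad\text{for all }w\in W_\ell\text{ and all integral $u$ of norm }1.
\end{equation}
As $y_1y_2\ne0$, the set $t(W_\ell)$ contains an open neighbourhood $\Omega_\ell'$ of $t_\ell$. Put $M=8|a|\,2^{v_2(n_0)}$.

\emph{Step 2: a rational solution.} Apply Lemma~\ref{lem:CTSSD} to the $P_i(\phi_c(y))$ with $P_i\mid R_2$, taking $y_\infty$ large. We get $t_0\in\phi_c(\QQ)$, lying in every $\Omega'_\ell$, with $t_0+b_2>0$ and $P_i(t_0)\in\cN$ for all $i$. Let $E$ be the set of primes outside $S$ at which $t_0$ is not integral.

Choose a finite set $E'$ of primes outside $S\cup E$ whose classes generate $(\ZZ/M\ZZ)^*$, each satisfying $\leg a\ell=1$ or $\leg{a\delta_1}\ell=1$. This is possible because the two characters are distinct. By weak approximation there is $w_0\in Y_{t_0}(\QQ)$ such that:
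\begin{itemize}
\item $c_1$ and $c_2$ have the sign of $a$;
\item $c_1\equiv c_2\equiv c\bmod\ell$ for $\ell\in E$;
\item $v_\ell(c_1)=\pm1$ and $v_\ell(c_2)=0$ for $\ell\in E'$.
\end{itemize}
We check that these conditions can be met locally. At the real place take $c_1=c$, with $x_2$ large and positive if $a>0$, and with $x_2=0$ if $a<0$. For $\ell\in E$ take $c_1=c_2=c$. The two right-hand sides of \eqref{eq:par} are then non-integral and differ by an integer, so they lie in the same square class. For $\ell\in E'$ use Lemma~\ref{lem:local}. Note that $F=\QQ(\sqrt D)$ is a real quadratic field and that $\eta\ne0$.

\emph{Step 3: one prime in the denominator.} Let $S_1\supset S\cup E\cup E'$ be a finite set outside which $c_1$, $c_2$ and $\eta$ are units. For $\ell\in E$, the prime $\ell$ splits in $F$ and $\N\eta$ is integral by \eqref{eq:pell}. So there is $\alpha_\ell\in F_\ell^*$ such that $\eta\alpha_\ell/\bar\alpha_\ell$ is integral. For $\ell\in E'$ let $\alpha_\ell$ be a power of $\sqrt D$, so that $\alpha_\ell/\bar\alpha_\ell=\pm1$. For the other $\ell\in S_1$ put $\alpha_\ell=1$. By the choice of $E'$, the powers can be selected so that
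\[
m=\prod_{\ell\in E\cup E'}\ell^{\,v_\ell(\N\alpha_\ell)}\equiv1\bmod M.
\]

Hecke's theorem gives a totally positive $\alpha\in F$, close to the $\alpha_\ell$, whose divisor away from $S_1$ is a prime ideal of prime norm $p$. Then $\N\alpha=pm$, and $\alpha$ is close to $1$ at the primes dividing $M$. Hence $p\equiv1\bmod M$.

Let $w_1=(\alpha/\bar\alpha)*w_0$ and $t_1=t(w_1)$. By Lemma~\ref{lem:move}, the number $t_1$ lies in every $\Omega'_\ell$, is integral outside $S\cup\{p\}$, is not integral at $p$, and satisfies $P_i(t_1)\in\cN$ for all $i$.

\emph{Step 4: removing $p$.} Both $-1$ and $a$ are squares in $\QQ_p$. If $c_j\in-t_1+\ZZ_p$, then the right-hand side of \eqref{eq:par} lies in $-t_1^2(1+p\ZZ_p)$. So $Y_{t_1}(\QQ_p)$ has points with $c_1,c_2\in-t_1+\ZZ_p$. At such a point
\begin{equation}\label{eq:atp}
D\equiv1\bmod p,\qquad e_1+e_2-t_1\in\ZZ_p.
\end{equation}
Apply Proposition~\ref{prop:unit} to $t_1$ and $S\cup\{p\}$. Use such a point at $p$, a point of $W_\ell$ at each $\ell\in S$, and $w_1$ at the real place. We obtain $w\in Y_{t_1}(\QQ)$ and a unit $\varepsilon$ of the corresponding quadratic field. Put
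\[
u=\varepsilon^{N},\qquad N=2^{v_2(p-1)-2}N',\qquad t=t(u*w),
\]
where $N'$ is odd and divisible by all odd numbers up to a large bound. Then $n_0\mid N$. We examine $t$ at each prime.

For $\ell\in S$ we have $t\in\Omega_\ell$ by \eqref{eq:stay}.

At $p$ the unit $\varepsilon$ is a non-residue, so $u$ is close to one of the two elements $\pm(\sqrt{-1},-\sqrt{-1})$ of $\QQ_p\times\QQ_p$. By Lemma~\ref{lem:move}(i) and \eqref{eq:atp}, we get $t\in\ZZ_p$.

Let $\ell\notin S\cup\{p\}$. If $c_1,c_2$ are units, then $t\in\ZZ_\ell$ by Lemma~\ref{lem:move}(ii). Otherwise $\ell$ ramifies, and the local group of elements of norm $1$ is the product of $\{\pm1\}$ and a pro-$\ell$ group. At these finitely many primes $u$ is close to $1$, so $t$ is close to $t_1$ and hence integral.

Finally, $P_i(t)\in\cN$ for all $i$ by Lemma~\ref{lem:move}(iii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
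We may assume that all $P(t_v)\ne0$. Take $\kappa$ from Lemma~\ref{lem:kappa} and $\mathcal L$ from Proposition~\ref{prop:conic}. For $\ell\in\mathcal L$ replace $t_\ell$ by an integer at which $P$ is non-zero and divisible by $\ell$. These primes split, so no norm condition is affected.

Apply Proposition~\ref{prop:norms} to the monic polynomials $\kappa^{\deg P_i}P_i(t/\kappa)$ and the points $\kappa t_p$. Let $S$ contain $\mathcal L$ and the primes occurring in $\kappa$ or $q$. After dividing by $\kappa$ we obtain $t\in\ZZ$, close to $t_p$ for $p\in S$, with $P(t)\in\cN$.

For $p\mid q$, the quotient $P(t)/P(t_p)$ is the square of an element of $1+q\ZZ_p$. So $P(t)$ is represented over $\ZZ_p$ by a pair congruent to $(x_p,y_p)$ modulo $q$. Proposition~\ref{prop:conic} now gives the integral point. Zariski density follows because the component at a split prime can be chosen freely.
\end{proof}

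\begin{proof}[Proof of Theorem~\ref{thm:four}]
Let $K$ be the splitting field of $f$ and let $\kappa=f(1,0)$. Then $\kappa f$ is the norm form on a lattice $\Lambda$ with $qO_K\subset\Lambda\subset O_K$ for some $q$. If some $t_p+h_i$ vanishes, we add $\kappa p^{2k}$ to $t_p$ with $k$ large. So we may assume that all $\kappa(t_p+h_i)$ lie in $\cN_p$.

Take disjoint sets $\mathcal L_i$ from Proposition~\ref{prop:conic} for the four polynomials $\kappa(t+h_i)$. For $\ell\in\mathcal L_i$ change $t_\ell$ so that $\ell\mid t_\ell+h_i$, keeping all four values non-zero. Proposition~\ref{prop:norms}, applied to the polynomials $t+\kappa h_i$ at the points $\kappa t_p$, gives $t\in\ZZ$ close to $t_p$ at the relevant primes, with all $\kappa(t+h_i)\in\cN$. By Proposition~\ref{prop:conic}, each of these numbers is the norm of an element of $\Lambda$. Varying $t_p$ at one further split prime gives infinitely many $t$.
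\end{proof}

\section{Five linear factors}\label{sec:five}
Number the $h_i$ so that $h_1\equiv h_2\bmod3$. For $\{i,j,k\}=\{1,2,3\}$ put
\[
F(\tau)=(\tau+h_1)(\tau+h_2)(\tau+h_3),\qquad G_i(\tau)=(\tau+h_i)^2-(h_i-h_j)(h_i-h_k).
\]
By the duplication formula on the elliptic curve $y^2=F(\tau)$, the function
\begin{equation}\label{eq:psi}
\Psi(\tau,s)=-h_i+\frac{G_i(\tau)^2-as^2}{4F(\tau)}
\end{equation}
does not depend on $i\in\{1,2,3\}$. The equation $t=\Psi(\tau,s)$ reads
\[
as^2=\Phi_t(\tau),\qquad\text{where }\Phi_t=G_i^2-4(t+h_i)F.
\]
The roots of $\Phi_t$ are the abscissae of the four halves of a point with abscissa $t$. So $\Phi_t$ is separable if $F(t)\ne0$, and the same holds modulo odd primes of good reduction. The polynomials $F$, $\Phi_{-h_4}$ and $\Phi_{-h_5}$ are pairwise coprime.

\begin{lemma}\label{lem:five}
For every prime $p$ let $t_p=\Psi(\tau_p,s_p)\in\ZZ_p$, where $\tau_p,s_p\in\QQ_p$. Assume that $\tau_p+h_i\in\cN_p$ for $i\le3$ and that $t_p+h_j\in\cN_p$ for $j=4,5$. Then there is $t\in\ZZ$, arbitrarily close to $t_p$ for $p$ in any finite set $S$, with $t+h_i\in\cN$ for all $i\le5$.
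\end{lemma}
\begin{proof}
We may assume that all $s_p\ne0$ and that $S$ contains the primes dividing $6a\prod_{i<j}(h_i-h_j)$. Add to $S$ a large split prime $\ell$. Using Weil's bound, choose the data at $\ell$ anew, with $\tau_\ell,s_\ell$ integral, $F(\tau_\ell)$ a unit, and $\Phi_{-h_4}(\tau_\ell)$, $\Phi_{-h_5}(\tau_\ell)$ non-residues.

We apply the theorem of Green and Tao on linear forms in primes \cite[Cor.~1.7]{GT}, in the manner of \cite{HSW}. It gives $S$-integers $(\lambda,\mu)$, close to $(\tau_p,1)$ for $p\in S$, such that
\[
\mu,\quad\lambda+h_1\mu,\quad\lambda+h_2\mu,\quad\lambda+h_3\mu
\]
are positive $S$-units times distinct primes $\ell_0,\ell_1,\ell_2,\ell_3\notin S$. There is no local obstruction, since four lines through the origin do not cover $\FF_p^2$ when $p\ge5$. By reciprocity the $\ell_i$ split in $K$ and the four numbers lie in $\cN$.

Put $\tau=\lambda/\mu$, so that $F(\tau)\in\cN$. By \eqref{eq:psi}, we have $\Psi(\tau,s)+h_i\in\cN$ for $i\le3$ and all $s\in\QQ^*$. For $j=4,5$, the quadratic $\Psi(\tau,s)+h_j$ in $s$ is irreducible, and its leading coefficient $-a/4F(\tau)$ lies in $\cN$.

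At each $\ell_i$, the number $\Phi_t(\tau)$ is a non-zero square for every $t\in\ZZ_{\ell_i}$, because the term $G_i^2$ dominates (for $i=0$ use $G_1^2$). So every $t\in\ZZ_{\ell_i}$ is a value of $\Psi(\tau,\cdot)$. At the other primes $p\notin S$, this polynomial has integral coefficients and takes at least three values modulo $p$. We can therefore apply Proposition~\ref{prop:norms} to the two quadratics, with the set $S\cup\{\ell_0,\dots,\ell_3\}$. If $s$ is the resulting number, then $t=\Psi(\tau,s)$ is as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:five}]
We construct the local data for Lemma~\ref{lem:five}.

If $p$ splits, then any $t_p\in\ZZ_p$ with $P(t_p)\ne0$ will do, since $\Phi_{t_p}(\tau_p)$ is a square when $|\tau_p|_p$ is large.

Let $p$ be odd and inert. Choose $\tau_p\in\ZZ_p$ with $F(\tau_p)$ a unit. For $p=3$ our numbering makes this possible. The set $\Psi(\tau_p,1+p\ZZ_p)$ is a full residue class modulo $p$, different from that of $\Psi(\tau_p,0)$. If it contains both $-h_4$ and $-h_5$, take $s_p=0$. Otherwise it contains a $t_p$ for which $t_p+h_4$ and $t_p+h_5$ have even valuation.

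For (i), let $M$ be the product of all primes up to a sufficiently large bound depending on $P$. The prime $2$ splits, so only the ramified primes remain, and they do not divide $M$. At such a prime Weil's bound gives $\tau_p\in\ZZ_p$ for which the $\tau_p+h_i$ with $i\le3$, and the $\Phi_{-h_j}(\tau_p)$ with $j=4,5$, are all non-zero squares modulo $p$. We take $s_p=0$.

At an inert prime $p\nmid M$ we can moreover prescribe any $t_p$ with $P(t_p)$ a unit. Indeed, Weil's bound gives $\tau_p\in\ZZ_p$ such that $F(\tau_p)$ is a unit and $\Phi_{t_p}(\tau_p)/a$ is a non-zero square modulo $p$. Since $t_p$ is free at the split primes, Lemma~\ref{lem:five} and Proposition~\ref{prop:conic} give both claims of (i), exactly as in the last two proofs of Section~\ref{sec:proof}.

For (ii) we have $a=-1$, and only $p=2$ remains. Take $\tau_2=2-h_1$ and $s_2=4$. Then $\tau_2+h_i\equiv2\bmod8$, so these numbers lie in $\cN_2$. Also $G_1(\tau_2)\equiv4\bmod32$. Hence $G_1(\tau_2)^2+16$ and $4F(\tau_2)$ both lie in $32(1+4\ZZ_2)$. It follows that $t_2+h_i\equiv1\bmod4$ for all $i$, and Lemma~\ref{lem:five} applies. An integer in $\cN$ is a sum of two integral squares, and varying $t_5$ gives infinitely many $t$.
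\end{proof}

\end{document}
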